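\documentclass[12pt, reqno]{amsart}

\usepackage[a4paper, centering, total={170mm,240mm}]{geometry}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=purple, urlcolor=blue]{hyperref}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\EE{\mathbb{E}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}

\newtheorem{prop}{\bf Proposition}[section]
\newtheorem{thm}[prop]{\bf Theorem}
\newtheorem{lem}[prop]{\bf Lemma}
\newtheorem{cor}[prop]{\bf Corollary}

\begin{document}

\title[Hyperbolicity and proper actions on spaces of cotype 2]{Hyperbolicity and proper affine actions on Banach spaces of cotype 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every countable group, and more generally every second countable locally compact group, acts properly by affine isometries on a reflexive Banach space of cotype $2$. We also prove that every metric space embeds coarsely into a Banach space of cotype $2$. As consequences, no sequence of graphs is an expander with respect to all spaces of finite cotype, the sharp metric cotype inequality fails in general, and a coarse embedding between Banach spaces does not imply the existence of a uniform one. The main tool is the fact that the metric of an arbitrary hyperbolic space is conditionally negative definite up to an $\ell^1$ error.
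\end{abstract}

\maketitle

\section{{\bf Introduction}}

In \cite{Ver}, Vergara showed that hyperbolic groups act properly on subspaces of $L^1$ by uniformly Lipschitz affine maps, and observed that this cannot be true for all groups. The purpose of this paper is to show that one of the main geometric features of $L^1$, its cotype, is compatible with proper actions of \emph{every} countable group, and with coarse embeddings of \emph{every} metric space.

All vector spaces will be real. An affine action of a group $G$ on a Banach space $E$ has the form $s\cdot v=\pi(s)v+b(s)$, where $\pi$ is a representation and $b(st)=\pi(s)b(t)+b(s)$. It is proper if $\|b(s)\|\to\infty$ as $s$ leaves the compact subsets of $G$. A map $f$ between metric spaces is a coarse embedding if
\begin{align*}
\rho_1(d(x,y))\leq d(f(x),f(y))\leq\rho_2(d(x,y))
\end{align*}
for some nondecreasing functions $\rho_1,\rho_2$ with $\rho_1(t)\to\infty$. A normed space has cotype $q\in[2,\infty)$ with constant $K$ if, for every finite family of vectors $(v_j)$,
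\begin{align*}
\Big(\sum_j\|v_j\|^q\Big)^{1/q}\leq K\Big(\EE\Big\|\sum_j\eps_jv_j\Big\|^2\Big)^{1/2},
\end{align*}
where the $\eps_j$ are independent uniform signs. Cotype $2$ is the strongest of these conditions. For $1\leq p\leq 2$, the space $L^p$ has cotype $2$ with constant $\sqrt2$, by Khintchine's inequality \cite{Sza}.

A uniformly Lipschitz affine action on a subspace of $L^1$ becomes isometric for the equivalent norm $\sup_s\|\pi(s)v\|$, so it may be viewed as an isometric action on a space of cotype $2$. Proper actions of this kind were obtained in \cite{Ver,DruMac,Gar}; see also \cite{GarZhe} for actions on $\ell^p$. Gartland, Vergara and Zheng \cite{GaVeZh} recently proved that a countable group has one if and only if it embeds coarsely into $L^1$. This excludes the groups containing expanders \cite{Gro03,Osa}. In the other direction, every second countable locally compact group acts properly on some reflexive space, by Brown--Guentner \cite{BroGue} and Haagerup--Przybyszewska \cite{HaaPrz}. Their spaces are sums of $L^p$ spaces with $p\to\infty$, and have no finite cotype. Finally, Lafforgue \cite{Laf} proved that a cocompact lattice in $\operatorname{SL}_3(\Q_p)$ fixes a point whenever it acts by affine isometries on a space of nontrivial type. The case of finite cotype was left between these results.

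The norm used in \cite{Ver} is the sum of an $\ell^1$ norm and the square root of a positive quadratic form. The form is not invariant, and the $\ell^1$ norm absorbs the defect. We will use an invariant form which is not positive, and let the $\ell^1$ norm absorb the defect of positivity. This is made possible by the following criterion.

\begin{thm}\label{Thm_crit}
Let $(V,|\cdot|)$ be a normed space of cotype $2$ with constant $K$. Let $B$ be a symmetric bilinear form on $V$, not necessarily bounded, such that
\begin{align*}
B(v,v)\geq-|v|^2,\quad\forall v\in V.
\end{align*}
Put $N(v)=(B(v,v)+2|v|^2)^{1/2}$. Then there is a norm $\|\cdot\|$ on $V$ such that $N\leq\|\cdot\|\leq 3N$. It has cotype $2$ with constant $3(1+2K^2)^{1/2}$, and it is preserved by every linear bijection that preserves $B$ and $|\cdot|$.
\end{thm}

The forms to which we apply this criterion come from hyperbolic geometry. Write $(x|y)_o=\frac12(d(x,o)+d(y,o)-d(x,y))$. A metric space $M$ is $\delta$-hyperbolic if
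\begin{align*}
(x|z)_o\geq\min\{(x|y)_o,(y|z)_o\}-\delta,\quad\forall x,y,z,o\in M.
\end{align*}
We do not assume that $M$ is geodesic or locally compact. Let $V(M)$ be the space of finitely supported functions $v:M\to\R$ with $\sum_xv(x)=0$.

\begin{thm}\label{Thm_hyp}
If $M$ is a $\delta$-hyperbolic metric space with $\delta>0$, then
\begin{align*}
\sum_{x,y\in M}v(x)v(y)d(x,y)\leq 12\,\delta\,\|v\|_1^2,\quad\forall v\in V(M).
\end{align*}
\end{thm}

The constant does not depend on the size of the support of $v$. This matters because, as noticed by Gromov \cite{Gro87}, any metric becomes hyperbolic after taking a logarithm. We thus obtain our first main result. Here $\Isom(M)$ is regarded as a discrete group.

\begin{thm}\label{Thm_emb}
For every metric space $M$, there exist a Banach space $E$ of cotype $2$ with constant $7$, an affine isometric action of $\Isom(M)$ on $E$, and an equivariant map $f:M\to E$ such that, for all $x\neq y$,
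\begin{align*}
1\leq\frac{\|f(x)-f(y)\|}{\left(8+\frac16\log_2(1+d(x,y))\right)^{1/2}}\leq 3.
\end{align*}
Moreover, there is a separable Banach space of cotype $2$ into which every separable metric space embeds coarsely.
\end{thm}

Whether there are expanders, or even arbitrary metric spaces, which do not embed coarsely into any Banach space of finite cotype is a well-known problem; see \cite{Pis,MenNao14,Ost,EsMeNa}. Such expanders exist for spaces of nontrivial type \cite{Laf,MenNao14}, and for Banach lattices of finite cotype \cite{Oza}. As far as we know, the general problem was open. Theorem \ref{Thm_emb} answers it in the negative. Together with \cite{BGLMPS}, it also shows that cotype $2$ does not imply Property (H) of Kasparov and Yu.

Theorem \ref{Thm_emb} already provides proper actions for all countable groups. A local version of the argument makes the space reflexive.

\begin{thm}\label{Thm_groups}
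Every second countable locally compact group admits a continuous proper affine isometric action on a separable reflexive Banach space of cotype $2$.
\end{thm}

By the results recalled above, one cannot ask in addition that the space have nontrivial type, or that it be isomorphic to a subspace of $L^1$.

The map in Theorem \ref{Thm_emb} is not continuous, and it grows slowly. Both defects can be removed at the cost of a larger cotype, and we determine this cost exactly.

\begin{thm}\label{Thm_snow}
Let $q\in[2,\infty)$ and $\theta=1-2/q$.
\begin{itemize}
\item[a)] Assume that $q>2$. For every metric space $M$, there exist a Banach space $E$ of cotype $q$ with constant $\sqrt e$, an affine isometric action of $\Isom(M)$ on $E$, and an equivariant map $f:M\to E$ such that
\begin{align*}
\|f(x)-f(y)\|=d(x,y)^\theta,\quad\forall x,y\in M.
\end{align*}
\item[b)] Let $g$ be a map from the closed unit ball of $c_0$ to a Banach space of cotype $q$. If its modulus of continuity satisfies $\omega(t)=o(t^\theta)$ as $t\to0$, then
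\begin{align*}
\inf\{\|g(x)-g(y)\|\,:\,\|x-y\|_\infty=1\}=0.
\end{align*}
\end{itemize}
\end{thm}

We end with two applications to the nonlinear geometry of Banach spaces. The first concerns the question of whether coarse and uniform embeddability are equivalent for Banach spaces; see \cite{Kal08,Ros}. A uniform embedding is an injective map which is uniformly continuous and has a uniformly continuous inverse. The second concerns the metric cotype inequality
\begin{align}\label{metric_cotype}
\sum_{j=1}^n\EE\left\|f\left(x+\tfrac m2e_j\right)-f(x)\right\|^q\leq C^qm^q\,\EE\|f(x+\eta)-f(x)\|^q,\quad\forall f:\Z_m^n\to E,
\end{align}
where $m$ is even, and $x\in\Z_m^n$ and $\eta\in\{-1,0,1\}^n$ are uniformly distributed. Mendel and Naor \cite{MenNao08} proved that $E$ has cotype $q$ if and only if, for some $C$, this holds for every $n$ with some $m=m(n)$. They showed that one can take $m=O(n^{1/q})$ when $E$ also has nontrivial type, and asked whether this sharp bound holds in general; see also \cite{EsMeNa}. The general bound $m=O(n^{1+1/q})$ was proved in \cite{GiMeNa}.

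\begin{cor}\label{Cor}
\leavevmode
\begin{itemize}
\item[a)] There is a separable Banach space into which $c_0$ embeds coarsely but not uniformly.
\item[b)] For every $q\in[2,\infty)$, there is a Banach space $E$ of cotype $q$ for which \eqref{metric_cotype} forces $m\geq c\sqrt{n\log n}$ if $q=2$, and $m\geq c\sqrt n$ if $q>2$. Here $c>0$ depends only on $C$ and $q$.
\end{itemize}
\end{cor}

\subsection*{Organisation of the paper}
Theorem \ref{Thm_crit} is proved in Section \ref{S_crit}. Section \ref{S_hyp} contains a clustering lemma and the proofs of Theorems \ref{Thm_hyp} and \ref{Thm_emb}. The same lemma gives Theorem \ref{Thm_groups} in Section \ref{S_groups}. Section \ref{S_snow} deals with Theorem \ref{Thm_snow} and Corollary \ref{Cor}.

\section{{\bf A sufficient condition for cotype $2$}}\label{S_crit}

The function $N$ need not satisfy the triangle inequality. However, $B$ satisfies a Cauchy--Schwarz inequality with respect to $N$, and this allows us to define an equivalent norm by duality.

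\begin{proof}[Proof of Theorem \ref{Thm_crit}]
The function $N$ is absolutely homogeneous, and the hypothesis gives $N(v)\geq|v|$. For $v,w\in V$ and $t\in\R$, we have
\begin{align*}
B(v+tw,v+tw)\geq-|v+tw|^2\geq-2|v|^2-2t^2|w|^2.
\end{align*}
In other words, $N(v)^2+2tB(v,w)+t^2N(w)^2\geq0$ for all $t$. Hence
\begin{align}\label{CS}
|B(v,w)|\leq N(v)N(w).
\end{align}
Define
\begin{align*}
p(v)=\sup\{|B(v,w)|\,:\,N(w)\leq1\},\qquad \|v\|=p(v)+2|v|.
\end{align*}
By \eqref{CS}, $p$ is a seminorm with $p\leq N$. Therefore $\|\cdot\|$ is a norm and $\|v\|\leq3N(v)$. On the other hand,
\begin{align*}
N(v)^2=B(v,v)+2|v|^2\leq p(v)N(v)+2|v|N(v)=\|v\|N(v),
\end{align*}
so $N(v)\leq\|v\|$. The norm is defined in terms of $B$ and $|\cdot|$ only, which gives the invariance.

Now let $v_1,\ldots,v_n\in V$ and $S=\sum_j\eps_jv_j$. Since $B$ is bilinear, $\EE B(S,S)=\sum_jB(v_j,v_j)$. Thus
\begin{align*}
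\sum_jN(v_j)^2=\EE B(S,S)+2\sum_j|v_j|^2\leq\EE B(S,S)+2K^2\,\EE|S|^2\leq(1+2K^2)\,\EE N(S)^2.
\end{align*}
Using $N\leq\|\cdot\|\leq3N$, we conclude that $\sum_j\|v_j\|^2\leq9(1+2K^2)\,\EE\|S\|^2$.
\end{proof}

When $K=\sqrt2$, the resulting constant is $3\sqrt5<7$.

\section{{\bf From hyperbolicity to coarse embeddings}}\label{S_hyp}

In a tree, the condition $(x|y)_o\geq t$ defines an equivalence relation on the points at distance at least $t$ from $o$, so it defines a positive definite kernel. In a hyperbolic space, we will approximate this condition by an equivalence relation adapted to a given function $v$. The error is controlled by the pairs whose Gromov product is just below $t$, and a given pair only contributes for a short interval of values of $t$. The greedy procedure that we use is of the kind employed in correlation clustering and in fitting tree metrics \cite{AiChNe,AilCha}. Approximation of hyperbolic spaces by trees in an average sense was also studied in \cite{ChaSlo}.

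\begin{lem}\label{Lem_cluster}
Let $M$ be a set and $\delta>0$. Let $\kappa:M\times M\to\R$ be a symmetric function such that
\begin{align}\label{ultra}
\kappa(x,y)\leq\kappa(x,x),\qquad\kappa(x,z)\geq\min\{\kappa(x,y),\kappa(y,z)\}-\delta,
\end{align}
for all $x,y,z\in M$. Write $\kappa_+=\max\{\kappa,0\}$. Then, for every finitely supported $v:M\to\R$,
\begin{align*}
\sum_{x,y\in M}v(x)v(y)\kappa_+(x,y)\geq-6\delta\sum_{\kappa(x,y)>-3\delta}|v(x)||v(y)|.
\end{align*}
\end{lem}

\begin{proof}
All sums below run over ordered pairs of points of $\supp v$. We put $w=|v|$ and $w(A)=\sum_{x\in A}w(x)$. Fix $t>0$, write $x\sim y$ if $\kappa(x,y)\geq t$, and let
\begin{align*}
e(t)=\sum_{t-3\delta\leq\kappa(x,y)<t}w(x)w(y).
\end{align*}
We claim that
\begin{align}\label{one_level}
\sum_{x\sim y}v(x)v(y)\geq-2e(t).
\end{align}

Let $Y_1=\{x\in\supp v\,:\,x\sim x\}$. By the first inequality in \eqref{ultra}, both points of any pair occurring in \eqref{one_level} belong to $Y_1$. We partition $Y_1$ into sets $C_1,C_2,\ldots$ as follows. Suppose that $Y_i\subset Y_1$ has been defined and is not empty. For $x\in Y_i$, let
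\begin{align*}
A_i(x)=\{y\in Y_i\,:\,y\sim x\}.
\end{align*}
Choose $p_i\in Y_i$ such that $w(A_i(p_i))$ is maximal, and set
\begin{align*}
C_i=\{y\in Y_i\,:\,\kappa(p_i,y)\geq t-2\delta\},\qquad Y_{i+1}=Y_i\setminus C_i.
\end{align*}
We have $p_i\in A_i(p_i)\subset C_i$, so the process stops after finitely many steps.

There are two types of pairs on which this partition disagrees with $\sim$. First, there are the unrelated pairs inside one of the sets $C_i$. Denote their weight by
\begin{align*}
e_i=\sum_{x,y\in C_i,\ x\not\sim y}w(x)w(y).
\end{align*}
By \eqref{ultra}, $\kappa(x,y)\geq t-3\delta$ for all $x,y\in C_i$. Therefore $\sum_ie_i\leq e(t)$.

Second, there are the related pairs whose points lie in two different sets. Let
\begin{align*}
D_i=\{y\in C_i\,:\,y\sim z\text{ for some }z\in Y_{i+1}\}.
\end{align*}
No point of $D_i$ is related to a point of $A_i(p_i)$. Indeed, if $p_i\sim a\sim y\sim z$ with $z\in Y_i$, then two applications of \eqref{ultra} give $\kappa(p_i,z)\geq t-2\delta$, and so $z\notin Y_{i+1}$. Since $\sim$ is reflexive on $Y_1$, it follows that $D_i$ and $A_i(p_i)$ are disjoint subsets of $C_i$, and that
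\begin{align*}
2\,w(D_i)\,w(A_i(p_i))\leq e_i.
\end{align*}
By the choice of $p_i$, we obtain
\begin{align*}
\sum_{y\in C_i,\ z\in Y_{i+1},\ y\sim z}w(y)w(z)\leq\sum_{y\in D_i}w(y)\,w(A_i(y))\leq w(D_i)\,w(A_i(p_i))\leq\frac{e_i}{2}.
\end{align*}
Counting both orders, the pairs of the second type have total weight at most $\sum_ie_i$. Hence
\begin{align*}
\sum_{x\sim y}v(x)v(y)\geq\sum_i\Big(\sum_{x\in C_i}v(x)\Big)^2-2\sum_ie_i\geq-2e(t),
\end{align*}
which proves \eqref{one_level}.

Finally, we integrate \eqref{one_level} over $t\in(0,\infty)$. The left-hand side gives $\sum v(x)v(y)\kappa_+(x,y)$. A pair $(x,y)$ contributes to $e(t)$ only when $\kappa(x,y)<t\leq\kappa(x,y)+3\delta$. This interval has length $3\delta$, and it meets $(0,\infty)$ only if $\kappa(x,y)>-3\delta$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_hyp}]
Fix $o\in M$. The function $\kappa(x,y)=(x|y)_o$ is nonnegative and satisfies \eqref{ultra}. Since $v$ has sum $0$, Lemma \ref{Lem_cluster} gives
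\begin{align*}
\sum_{x,y}v(x)v(y)d(x,y)=-2\sum_{x,y}v(x)v(y)(x|y)_o\leq12\,\delta\,\|v\|_1^2.
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_emb}]
Let $\rho(x,y)=\log_2(1+d(x,y))$. This is a metric on $M$, and
\begin{align}\label{log_ultra}
\rho(x,z)\leq\max\{\rho(x,y),\rho(y,z)\}+1,\quad\forall x,y,z\in M.
\end{align}
Let us check that $\rho$ is $1$-hyperbolic. This is equivalent to the inequality
\begin{align*}
\rho(x,z)+\rho(y,o)\leq\max\{\rho(x,y)+\rho(z,o),\ \rho(y,z)+\rho(o,x)\}+2,
\end{align*}
which is invariant under cyclic permutations of $(x,y,z,o)$. We may therefore assume that $\rho(x,y)$ is the smallest of the four distances on the right. Then \eqref{log_ultra} gives $\rho(x,z)\leq\rho(y,z)+1$ and $\rho(y,o)\leq\rho(o,x)+1$, as required.

Endow $V(M)$ with the $\ell^1$ norm and with the form
\begin{align*}
B(v,w)=-\frac1{12}\sum_{x,y\in M}v(x)w(y)\rho(x,y).
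\end{align*}
By Theorem \ref{Thm_hyp}, $B(v,v)\geq-\|v\|_1^2$. Let $E$ be the completion of $V(M)$ for the norm given by Theorem \ref{Thm_crit}. It has cotype $2$ with constant $7$.

The action is defined as in \cite{Ver}. Fix $o\in M$, let $\one_x$ be the indicator function of $\{x\}$, and put
\begin{align}\label{action}
\pi(s)v=v\circ s^{-1},\qquad b(s)=\one_{so}-\one_o,\qquad f(x)=\one_x-\one_o,
\end{align}
for $s\in\Isom(M)$, $v\in V(M)$ and $x\in M$. Each $\pi(s)$ preserves $B$ and $\|\cdot\|_1$, so it extends to an isometry of $E$. The map $b$ is a cocycle, and $\pi(s)f(x)+b(s)=f(sx)$. For $x\neq y$, we have
\begin{align*}
N(f(x)-f(y))^2=B(\one_x-\one_y,\one_x-\one_y)+8=\tfrac16\rho(x,y)+8,
\end{align*}
and the estimate in the statement follows from $N\leq\|\cdot\|\leq3N$.

For the last assertion, let $M$ be a countable dense subset of $C[0,1]$, so that $E$ is separable. Every separable metric space embeds isometrically into $C[0,1]$. Moving each point to a point of $M$ at distance at most $1$, and then applying $f$, we obtain a coarse embedding into $E$.
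\end{proof}

If $M$ is itself $\delta$-hyperbolic, the logarithm is not needed. The same proof then gives an equivariant map with $\|f(x)-f(y)\|^2$ comparable to $1+d(x,y)/\delta$ for $x\neq y$.

\section{{\bf From truncated kernels to actions on reflexive spaces}}\label{S_groups}

In order to obtain a reflexive space, we replace $\ell^1$ by $L^p$ with $p>1$. This is possible for a truncated kernel, because the error term in Lemma \ref{Lem_cluster} then involves only pairs at bounded distance. We will then add up the resulting representations, in the manner of \cite{BroGue,HaaPrz}.

Let $G$ be a second countable locally compact group with a left Haar measure, and let $\lambda$ be the representation by left translations. By Struble's theorem \cite{Str}, the topology of $G$ is induced by a left-invariant metric $d$ whose closed balls are compact. We write $|s|=d(s,e)$. For $R>0$, define
\begin{align*}
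\kappa_R(x,y)=\log_2\frac{1+R}{1+d(x,y)},\qquad B_R(v,w)=\frac1{12}\iint(\kappa_R)_+(x,y)\,v(x)w(y)\,dx\,dy.
\end{align*}

\begin{lem}\label{Lem_Lp}
For every $R>0$, there is $p\in(1,2]$ such that $B_R$ is a bounded bilinear form on $L^p(G)$, and $B_R(v,v)\geq-\|v\|_p^2$ for all $v\in L^p(G)$.
\end{lem}

\begin{proof}
Let $r=8(R+1)$, let $\beta$ be the Haar measure of a closed ball of radius $r$, and consider the operator
\begin{align*}
Tv(x)=\int_{d(x,y)\leq r}v(y)\,dy.
\end{align*}
Its norm is at most $1$ from $L^1$ to $L^\infty$, and at most $\beta$ on $L^2$, by the Schur test. By the Riesz--Thorin theorem, its norm from $L^p$ to $L^{p'}$ is at most $\beta^{2/p'}$, where $1/p+1/p'=1$. Choose $p\in(1,2]$ such that $\beta^{2/p'}\leq2$. Then
\begin{align}\label{local}
\iint_{d(x,y)\leq r}|v(x)||w(y)|\,dx\,dy\leq2\|v\|_p\|w\|_p.
\end{align}
The kernel $(\kappa_R)_+$ is bounded and vanishes when $d(x,y)\geq R$. Hence $B_R$ is bounded on $L^p(G)$, and it suffices to prove the lower bound for $v\in C_c(G)$.

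Partition $\supp v$ into finitely many nonempty Borel sets $P_i$ of diameter at most $\tau\leq\frac12$. Pick $x_i\in P_i$ and put $a_i=\int_{P_i}v$. By \eqref{log_ultra}, $\kappa_R$ satisfies \eqref{ultra} with $\delta=1$. Moreover, $\kappa_R(x,y)>-3$ implies $d(x,y)<r-1$. Lemma \ref{Lem_cluster} and \eqref{local} now give
\begin{align*}
\sum_{i,j}a_ia_j(\kappa_R)_+(x_i,x_j)\geq-6\sum_{d(x_i,x_j)<r-1}|a_i||a_j|\geq-6\iint_{d(x,y)\leq r}|v(x)||v(y)|\,dx\,dy\geq-12\|v\|_p^2.
\end{align*}
As $\tau\to0$, the left-hand side tends to $12B_R(v,v)$, because the kernel is uniformly continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_groups}]
For each $R>0$, take $p$ as in Lemma \ref{Lem_Lp}, and apply Theorem \ref{Thm_crit} to the form $B_R$ on $L^p(G)$. Denote the resulting space by $(E_R,\|\cdot\|_R)$. Since $B_R$ is bounded, $\|\cdot\|_R$ is equivalent to $\|\cdot\|_p$. Hence $E_R$ is separable and reflexive, and $\lambda$ is a strongly continuous isometric representation on it. Its cotype $2$ constant is at most $7$, independently of $R$.

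Fix a nonnegative function $\varphi\in C_c(G)$ with integral $1$, supported in the ball of radius $a$ around $e$. Put $L=\max\{1,\|\varphi\|_\infty\}$, so that $\|\varphi\|_p\leq L$ for all $p\geq1$. Let
\begin{align*}
c(s)=\lambda(s)\varphi-\varphi,\qquad\rho_R(x,y)=\log_2\big(1+\min\{d(x,y),R\}\big).
\end{align*}
We have $(\kappa_R)_+=\log_2(1+R)-\rho_R$, and $c(s)$ has integral $0$. By left invariance,
\begin{align*}
B_R(c(s),c(s))=\frac16\iint\big(\rho_R(sx,y)-\rho_R(x,y)\big)\varphi(x)\varphi(y)\,dx\,dy.
\end{align*}
For $x,y\in\supp\varphi$, we have $d(x,y)\leq2a$ and $|s|-2a\leq d(sx,y)\leq|s|+2a$. Therefore
\begin{align}
\|c(s)\|_R^2&\leq9\left(\tfrac16\log_2(1+|s|+2a)+8L^2\right)&&\text{for all }s\in G,\label{upper}\\
\|c(s)\|_R^2&\geq\tfrac16\log_2\frac{1+R}{1+2a}&&\text{if }|s|\geq R+2a.\label{lower}
\end{align}

For $k\geq1$, choose $R_k$ so that the right-hand side of \eqref{lower} is equal to $4^k$. Let $E$ be the $\ell^2$-sum of the spaces $E_{R_k}$, endowed with the diagonal representation. It is separable and reflexive, and it has cotype $2$ with constant $7$. Define
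\begin{align*}
b(s)=\left(2^{-k}c(s)\right)_{k\geq1}.
\end{align*}
The bound \eqref{upper} does not depend on $R$, so the series defining $b$ converges in $E$ uniformly on compact subsets of $G$. Thus $b$ is a continuous cocycle. By \eqref{lower},
\begin{align*}
\|b(s)\|^2\geq\#\{k\geq1\,:\,R_k+2a\leq|s|\},
\end{align*}
which tends to infinity with $|s|$. Hence the action is proper.
\end{proof}

\section{{\bf Snowflakes and uniform embeddings}}\label{S_snow}

We now prove Theorem \ref{Thm_snow}. The norm in part a) is a real interpolation norm between $\ell^1$ and the Lipschitz-free norm, and it is closely related to the free spaces over snowflakes studied by Kalton \cite{Kal04}. Its cotype will be estimated with the Riesz products of Salem and Zygmund \cite{SalZyg}.

\begin{proof}[Proof of Theorem \ref{Thm_snow} a)]
For $v\in V(M)$ and $h:M\to\R$, write $\langle h,v\rangle=\sum_xh(x)v(x)$. For $t>0$, define
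\begin{align*}
[v]_t=\sup\{\langle h,v\rangle\,:\,\|h\|_\infty\leq1,\ \Lip(h)\leq1/t\}.
\end{align*}
This is a norm on $V(M)$, and it is nonincreasing in $t$. The function $h(z)=\max\{1-d(z,x)/t,-1\}$ shows that $[\one_x-\one_y]_t=\min\{2,d(x,y)/t\}$. Hence
\begin{align*}
\int_0^\infty t^{\theta-1}[\one_x-\one_y]_t\,dt=c_\theta\,d(x,y)^\theta,\qquad c_\theta=\frac{2^{1-\theta}}{\theta(1-\theta)}.
\end{align*}
The vectors $\one_x-\one_y$ span $V(M)$, so
\begin{align*}
\|v\|=\frac1{c_\theta}\int_0^\infty t^{\theta-1}[v]_t\,dt
\end{align*}
is a finite norm, invariant under $\Isom(M)$. Let $E$ be the completion, and define the action and the map $f$ by \eqref{action}. Only the cotype of $E$ remains to be estimated.

Let $v_1,\ldots,v_n\in V(M)$ and $S=\sum_j\eps_jv_j$. Take $a_1,\ldots,a_n>0$ with $\sum_ja_j^2\leq1$. Fix $t>0$, and let $h_j:M\to\R$ satisfy $\|h_j\|_\infty\leq1$ and $\Lip(h_j)\leq a_j/t$. Consider the random function
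\begin{align*}
H(x)=\operatorname{Im}\prod_{j=1}^n\big(1+i\eps_ja_jh_j(x)\big).
\end{align*}
The $j$-th factor has modulus at most $\exp(a_j^2/2)$. Therefore $\|H\|_\infty\leq\sqrt e$. Changing one factor at a time, we also obtain
\begin{align*}
|H(x)-H(y)|\leq\sqrt e\sum_ja_j|h_j(x)-h_j(y)|\leq\sqrt e\,\frac{d(x,y)}{t}.
\end{align*}
Expanding the product shows that $\EE(\eps_jH)=a_jh_j$. Thus
\begin{align*}
\sum_ja_j\langle h_j,v_j\rangle=\EE\langle H,S\rangle\leq\sqrt e\,\EE[S]_t.
\end{align*}
Taking the supremum over the functions $h_j$, we get $\sum_ja_j[v_j]_{t/a_j}\leq\sqrt e\,\EE[S]_t$. We multiply by $t^{\theta-1}$ and integrate, which gives
\begin{align*}
\sum_ja_j^{1+\theta}\|v_j\|\leq\sqrt e\,\EE\|S\|.
\end{align*}
The sequence $(a_j^{1+\theta})$ is an arbitrary positive element of the unit ball of $\ell^{2/(1+\theta)}_n$, and the exponent conjugate to $2/(1+\theta)$ is $2/(1-\theta)=q$. Hence $(\sum_j\|v_j\|^q)^{1/q}\leq\sqrt e\,\EE\|S\|$.
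\end{proof}

For the converse, we smooth the map and apply the cotype inequality to its partial derivatives. This follows the smoothing and approximation method of \cite{MenNao08,GiMeNa}.

\begin{proof}[Proof of Theorem \ref{Thm_snow} b)]
Let $E$ be the target space and $K$ its cotype $q$ constant. Fix $n\geq1$ and $0<\sigma<\frac12$, and restrict $g$ to the cube $[-1,1]^n\subset c_0$. Define
\begin{align*}
\phi(u)=\frac1\sigma\cos^2\left(\frac{\pi u}{2\sigma}\right)\ \text{ for }|u|\leq\sigma,\qquad\phi(u)=0\ \text{ for }|u|>\sigma.
\end{align*}
This is a $C^1$ probability density with $\int(\phi')^2/\phi=\pi^2/\sigma^2$. Let $\Phi(y)=\prod_{j=1}^n\phi(y_j)$ and $F=g*\Phi$. Then $F$ is of class $C^1$ on a neighbourhood of $Q=[-\frac12,\frac12]^n$, and $\|F-g\|\leq\omega(\sigma)$ on $Q$.

For $\eps\in\{-1,1\}^n$, write $\partial_\eps=\sum_j\eps_j\partial_j$. With respect to the density $\Phi$, the variables $\phi'(y_j)/\phi(y_j)$ are independent and centred. By the Cauchy--Schwarz inequality,
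\begin{align}\label{TV}
\|\partial_\eps\Phi\|_{L^1}\leq\frac{\pi\sqrt n}{\sigma}.
\end{align}
Put $t=n^{-1/2}$. Let $\xi\in E^*$ have norm $1$, and let $h=\xi\circ g$. By convexity of the cube,
\begin{align*}
|h(x)-h(y)|\leq\omega(t)\left(1+\frac{\|x-y\|_\infty}{t}\right).
\end{align*}
It follows that the function
\begin{align*}
h_1(x)=\inf_{y\in[-1,1]^n}\left(h(y)+\frac{\omega(t)}{t}\|x-y\|_\infty\right)
\end{align*}
satisfies $\Lip(h_1)\leq\omega(t)/t$ and $0\leq h-h_1\leq\omega(t)$. Using the first bound for $h_1$, and \eqref{TV} for $h-h_1$, we obtain on $Q$
\begin{align*}
|\partial_\eps(h*\Phi)|\leq\frac{\omega(t)}{t}+\frac{\pi\sqrt n}{\sigma}\,\omega(t)\leq\frac{4\sqrt n}{\sigma}\,\omega(t).
\end{align*}
Since $\xi$ is arbitrary, the same bound holds for $\|\partial_\eps F\|$. The cotype inequality now gives, for all $x\in Q$,
\begin{align}\label{gradient}
\frac1n\sum_j\|\partial_jF(x)\|\leq n^{-1/q}\Big(\sum_j\|\partial_jF(x)\|^q\Big)^{1/q}\leq\frac{4K}{\sigma}\,n^{\frac12-\frac1q}\,\omega(t)=\frac{4K}{\sigma}\,\frac{\omega(t)}{t^\theta}.
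\end{align}

Let $x^{j,\pm}$ be the point obtained from $x$ by replacing its $j$-th coordinate with $\pm\frac12$. Then
\begin{align*}
\int_Q\|F(x^{j,+})-F(x^{j,-})\|\,dx\leq\int_Q\|\partial_jF(x)\|\,dx.
\end{align*}
Averaging over $j$ and using \eqref{gradient}, we find $j$ and $x\in Q$ such that
\begin{align*}
\|g(x^{j,+})-g(x^{j,-})\|\leq2\omega(\sigma)+\frac{4K}{\sigma}\,\frac{\omega(t)}{t^\theta}.
\end{align*}
The points $x^{j,+}$ and $x^{j,-}$ are at distance $1$. We conclude by letting $n\to\infty$, and then $\sigma\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
By Theorem \ref{Thm_emb}, $c_0$ embeds coarsely into a separable space of cotype $2$. For $q=2$, Theorem \ref{Thm_snow} b) applies to every uniformly continuous map, so not even the unit ball of $c_0$ embeds uniformly into this space. This proves a).

For b), endow $\Z_m^n$ with the maximum of the cyclic distances in the $n$ coordinates. Like every finite metric space, it embeds isometrically into $M=c_0$. The points $x$ and $x+\frac m2e_j$ are at distance $m/2$, while $x$ and $x+\eta$ are at distance at most $1$.

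If $q=2$, we apply \eqref{metric_cotype} to the map given by Theorem \ref{Thm_emb}, and obtain
\begin{align*}
n\left(8+\tfrac16\log_2\left(1+\tfrac m2\right)\right)\leq81\,C^2m^2.
\end{align*}
This shows first that $m\geq c\sqrt n$, and then, for a smaller $c$, that $m\geq c\sqrt{n\log n}$. If $q>2$, we use instead the map given by Theorem \ref{Thm_snow} a), and obtain $n(m/2)^{\theta q}\leq C^qm^q$. Since $q-\theta q=2$, this gives $m\geq c\sqrt n$.
\end{proof}

\end{document}
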